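\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\ve}{\varepsilon}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Historic wandering domains in the quadratic H\'enon family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the real quadratic H\'enon family contains maps with a
contracting wandering domain in which every orbit has historic behavior.
This follows from a result on analytic unfoldings of a dissipative homoclinic
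tangency on a surface: one parameter suffices to create a non-trivial
contracting wandering domain, and two suffice to make it historic. The best
previous result needed five. In particular, some quadratic polynomial
automorphisms of $\mathbb C^2$ have wandering Fatou components. The proof uses
the passage times through nested saddle-nodes as additional parameters.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historic behavior and wandering domains}
Following Ruelle \cite{R}, a point $x$ has \emph{historic behavior} under a map
$f$ if its empirical measures
\[
\frac1n\sum_{i=0}^{n-1}\delta_{f^i(x)}
\]
do not converge. Takens \cite{T} asked whether such points can have positive
Lebesgue measure in a persistent class of smooth systems.

On surfaces, the problem has been approached through \emph{contracting
wandering domains}. These are non-empty connected open sets whose forward
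images are pairwise disjoint and have diameters tending to zero. Such a domain
is \emph{non-trivial} if its points are not attracted to a periodic orbit.
Quadratic interval maps have no non-trivial ones \cite{dMvS}. Colli and Vargas
\cite{CV} found them near an affine horseshoe with a tangency. Kiriki and Soma
\cite{KS} proved that historic ones occur densely in every Newhouse open set of
$C^r$ surface diffeomorphisms, $2\le r<\infty$. Finer statistical properties
were obtained in \cite{KNS,KLNSV}. These works perturb the map by infinitely
many bump functions, so they give no information on a prescribed family.

Berger and Biebler \cite{BB} removed this restriction for families with five
parameters which unfold five tangencies independently. They obtained the
$C^\infty$ and analytic cases, and the first polynomial automorphisms of
$\mathbb C^2$ with wandering Fatou components; see also the survey \cite{Be26}.
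Their method does not reach the H\'enon family
\begin{equation}\label{henon}
f_{a,b}(x,y)=(1-ax^2+y,\ bx),
\end{equation}
and they asked whether wandering Fatou components exist in degree at most four.
The real question for \eqref{henon} goes back to van Strien \cite{vS} and
Lyubich and Martens \cite{LM}, and is restated in \cite{KS}. Ou \cite{Ou}
excluded wandering domains for strongly dissipative infinitely renormalizable
maps with stationary combinatorics. Boro\'nski and \v Stimac \cite{BS}
announced wandering domains for H\'enon maps with a strange attractor, without
asserting contraction or historic behavior. We know of no earlier contracting
example in \eqref{henon}.

\subsection{Main results}
Let $(f_z)$ be a real-analytic family of diffeomorphisms of a real-analytic
surface, with $z$ near $0\in\mathbb R^d$. A saddle periodic point is
\emph{dissipative} if the product of its multipliers has modulus less than one.
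We call this modulus its \emph{Jacobian}. A quadratic homoclinic tangency
\emph{unfolds generically} if the splitting function of the two tangent curves
has non-zero differential in $z$. When $d=2$, the tangency then persists along
a curve of parameters, the \emph{tangency curve}.

\begin{maintheorem}\label{thmA}
Let $d=2$. Suppose that a dissipative saddle of $f_0$ has a quadratic homoclinic
tangency which unfolds generically, and that its Jacobian is not constant along
the tangency curve. Then there are $z$ arbitrarily close to $0$ such that $f_z$
has a contracting wandering domain $D$ with the following properties.
\begin{enumerate}[\rm(1)]
\item The $\omega$-limit set of every point of $D$ contains a horseshoe.
\item Every point of $D$ has historic behavior.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{thmB}
Let $d=1$. Suppose that a dissipative saddle of $f_0$ has a quadratic homoclinic
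tangency which unfolds generically. Then there are $z$ arbitrarily close to $0$
such that $f_z$ has a contracting wandering domain satisfying {\rm(1)}.
\end{maintheorem}

We make three comments.
\begin{itemize}
\item (Newhouse open sets) Every element of a Newhouse open set in the sense of
\cite{KS} is approximated by analytic diffeomorphisms which belong to a family
as in Theorem \ref{thmA}. So that theorem contains the main theorem of
\cite{KS}.
\item (Number of parameters) Theorem \ref{thmB} uses the least possible number
of parameters. Both theorems need only one tangency.
\item (Limitations) We treat analytic families only, and we do not obtain the
emergence estimates of \cite{BB}. As in the works above, we do not find an open
set of maps with historic behavior.
\end{itemize}

\begin{maincorollary}\label{corC}
For every sufficiently small $b\ne0$ there is an interval $\mathcal J_b$ with
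the following properties.
\begin{enumerate}[\rm(i)]
\item For a dense set of $a\in\mathcal J_b$, the map $f_{a,b}$ has a non-trivial
contracting wandering domain.
\item Every point of $\mathcal J_b\times\{b\}$ is a limit of parameters for which
the H\'enon map has a contracting wandering domain satisfying {\rm(1)} and
{\rm(2)}.
\end{enumerate}
Each of these domains lies in a wandering Fatou component in $\mathbb C^2$.
\end{maincorollary}

Our proof of historic behavior uses the second parameter in an essential way.

\begin{question}
Can the domain in Theorem \ref{thmB} be chosen with historic behavior?
\end{question}

\section{Outline of the proof}

\subsection{Critical chains}
A small box of width $\rho$ around a critical point is folded into a set of
width about $\rho^2$. If the tip of the fold lands on another critical point
with this accuracy, the process can be repeated. This is the mechanism of
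\cite{CV,KS,BB}. The difficulty is that each landing imposes one more equation
on the parameters.

\subsection{Passage times as parameters}
Near a saddle-node, the parameters for which the passage takes $n$ steps form
an interval of length about $n^{-3}$, at distance about $n^{-2}$ from the
bifurcation. The position in this interval, the Lavaurs phase, is a new
continuous parameter. The integer $n$ is still free. It moves a quantity
depending on the old parameter over a range $r=n^{-2}$, in steps of size
$r^{3/2}$. We use the phase to create another saddle-node, and so on. With $q$
nested saddle-nodes we reduce an error $r$ to $r^{(4/3)^q}$, and a continuous
parameter remains at the end.

Lavaurs maps were used to produce wandering domains of skew products in
\cite{ABDPR}. Berger and Biebler \cite{BB} suggested combining such techniques
with theirs in order to lower the degree. The use of the passage times appears
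to be new.

\subsection{Renewal}
An orbit depends on these new parameters only if it goes through the
saddle-nodes, and on the way it is expanded. To limit the expansion we build the
tower of saddle-nodes inside a renormalization close to a fixed composition of
two quadratic maps; compare \cite{Be18}. One critical point of this composition
escapes, so orbits can leave the renormalization. If its scale is $e^{-S}$, one
tower produces a new renormalization of scale at least $e^{-LS}$, and also $m$
landings. The constant $L$ does not depend on $m$. For large $m$, the domain
therefore shrinks fast enough to continue.

The part of a landing which is too coarse for the tower is handled by the Gap
Lemma. As in \cite{N,PT,KS}, we play a fixed horseshoe against a thick Cantor
set of a quadratic map.

\subsection{Historic behavior}
With two parameters we keep two towers and use them alternately. The orbit
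spends longer and longer times near two separate saddle-node orbits.

\section{Preliminaries}

Maps are holomorphic and preserve real points, except when we vary them in a
complex Banach space. A map on a compact set is defined on a neighborhood of it.
A \emph{word} is a composition of given maps. We write $D(a,r)$ for a disc, and
$A\asymp B$ if $|A/B|$ is bounded above and below. For thickness we refer to
\cite[Chapter 4]{PT}. We use the Gap Lemma: two Cantor sets whose thicknesses
have product greater than one intersect, unless one lies in a component of the
complement of the other.

\subsection{A strongly dissipative saddle}

\begin{lemma}\label{l:start}
Under the hypotheses of Theorem \ref{thmA} or \ref{thmB}, there are $z_0$
arbitrarily close to $0$ such that $f_{z_0}$ has a saddle periodic point with
multipliers $\sigma<-1<\lambda<0$ satisfying $|\lambda|\sigma^2<1$, a transverse
homoclinic point, and $d$ quadratic homoclinic tangencies whose splitting
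functions form coordinates at $z_0$.
\end{lemma}

\begin{proof}
After rescaling, the return maps which make $k$ turns near the given saddle
converge to $(x,y)\mapsto(y,y^2+a)$ as $k\to\infty$; see \cite[\S3.4]{PT}, and
\cite{GST} for a version without linearization. When $d=2$, the coordinate $s$
along the tangency curve disappears in the limit.

At $a=-2$, the $2$-cycle of $y^2+a$ has multiplier $-4$. It has a non-critical
homoclinic orbit, and a non-critical backward orbit of the critical point
converges to it. Its non-critical preimages accumulate on $-2$, and the critical
value crosses them transversally as $a$ increases. So for large $k$ the return
map has a $2$-cycle with a transverse homoclinic point and a generically
unfolding quadratic tangency. The product of its multipliers is positive and
tends to zero. This settles the case $d=1$.

Let $d=2$, and let $j(s)$ be the Jacobian of the given saddle. Work near a point
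where $j'\ne0$. Along the new tangency curve, the $s$-derivative of
$\log|\lambda|$ is $2kj'/j+O(1)$, and that of $\sigma$ tends to zero. Hence
$\log|\lambda|/\log|\sigma|$ has non-zero derivative for large $k$.

Take an arc of the unstable manifold crossing the local stable manifold at a
transverse homoclinic point, and its $n$-th image. Take likewise the $m$-th
preimage of an arc of the stable manifold. Along the tangency curve, the
splitting function of these two arcs near the tangency is
$A(s)\lambda^n-B(s)\sigma^{-m}$. Here $A,B$ are holomorphic and $A\asymp B\asymp1$,
uniformly in $n,m$. Choose large $n,m$ so that the two terms have the same sign
and comparable size at some $s_0$. The logarithm of their ratio has derivative
$\asymp n$, so it has a simple zero near $s_0$. This gives the second tangency.
\end{proof}

From now on $z$ is close to $z_0$.

\subsection{Crossed maps}
Choose coordinates in which the saddle is the center of the closed unit bidisc
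$\mathbb B\subset\mathbb C^2$, with local stable manifold $x=0$ and local
unstable manifold $y=0$. A \emph{horizontal curve} is the graph of a function
$\gamma$ on $|x|\le1$ with $\|\gamma\|=\sup|\gamma|<1$. As in \cite{HO}, a map
$\Theta$ is \emph{crossed} if there are functions $\cX,\mathcal Y$ on $\mathbb B$,
of modulus less than one, such that
\[
\Theta(\cX(\bar x,y),y)=(\bar x,\mathcal Y(\bar x,y)).
\]
We allow $\Theta$ to have rank one. A crossed map takes a piece of each
horizontal curve onto a horizontal curve. By its \emph{inverse branch} we mean
the inverse of this map in the coordinate $x$.

The transverse homoclinic point gives two crossed iterates $F_0,F_1$ of $f_z$
which define a horseshoe. We take for $F_0$ an odd power of the return map at the
saddle, and now write $\sigma,\lambda$ for its multipliers. For
$\omega\in\{0,1\}^n$ let $F_\omega$ be the composition, applied from left to
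right. We use the following standard facts \cite[Chapters 2 and 4]{PT}.
\begin{enumerate}[(H1)]
\item The inverse branches $\iota_\omega$ of $F_\omega$ satisfy
$C^{-n}\le|\iota_\omega'|\le C\theta_0^n$ with $\theta_0<1$. Any two horizontal
curves in the image of $F_\omega$ are $C\theta_0^n$-close. If $\omega=0^n$, then
$\iota_\omega(0)=0$, $\iota_\omega'\asymp\sigma^{-n}$, and these curves have norm
$O(|\lambda|^n)$.
\item The local unstable manifolds of the horseshoe are horizontal curves, which
we call \emph{leaves}. The difference of two leaves has comparable size at all
points. The leaves meet each real vertical line in a dynamically defined Cantor
set.
\end{enumerate}

\subsection{Folds}
Each tangency in Lemma \ref{l:start} gives an iterate $\Gamma=(\Gamma_1,\Gamma_2)$
from a neighborhood of a point $(c,0)$ into $\mathbb B$. At $z_0$, the function
$\Gamma_1(\cdot,0)$ has a double zero at $c$, and $\partial_y\Gamma_1\ne0$. We may
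assume $0<|c|<10^{-4}$ and $|\Gamma_2|<1/2$. Constants denoted by $C$, $C_i$ and
$\ve_0$ depend only on $F_0$, $F_1$ and these one or two maps $\Gamma$.

For a crossed map $\Theta$ and a horizontal curve $\delta$, put
\[
\Delta(x,\bar x)=\Gamma_1(x,\delta(x))-\cX(\bar x,\Gamma_2(x,\delta(x))).
\]
The first coordinate $\bar x$ of $\Theta\Gamma(x,\delta(x))$ is the solution of
$\Delta=0$. If $\Delta=\partial_x\Delta=0$ at $(x_\delta,\bar x_\delta)$, we call
$x_\delta$ the \emph{critical point} and $\bar x_\delta$ the \emph{tip} of $\delta$.
Let $\beta$ be the corresponding value of $\partial_{\bar x}\cX$.

\begin{lemma}[Fold Lemma]\label{l:fold}
There is $\ve_0\ll|c|$ with the following property. Suppose that $|\cX|<\ve_0$,
$\|\delta\|<\ve_0$ and $|\bar x_\delta-c|<|c|/2$.
\begin{enumerate}[\rm(1)]
\item Put $A=-\partial_x^2\Delta/2\beta\asymp1/\beta$. For
$|A||x-x_\delta|^2\le4|c|$ we have
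\[
\bar x=\bar x_\delta-A(x-x_\delta)^2(1+\theta),\qquad
|\theta|<\tfrac1{100},\quad \theta=O(|\bar x-\bar x_\delta|+|\beta|^{1/3}).
\]
\item If $\|\delta'-\delta\|\le\ve_0|\beta|$, then $\delta'$ has a tip. The number
$\beta(\bar x_{\delta'}-\bar x_\delta)$ is an average of values of $\delta'-\delta$
at real points near $c$, times a factor $\asymp1$ of fixed sign.
\item If $\rho^2\le\ve_0|\beta|$, $|x-x_\delta|\le\rho$ and
$|y-\delta(x)|\le\rho^2$, then the first coordinate of $\Theta\Gamma(x,y)$ is within
$C\rho^2/|\beta|$ of $\bar x_\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\ve_0$, the function $\Delta(\cdot,\bar x)$ has one critical point near
$c$, and $\partial_x^2\Delta\asymp1$. Each $\cX(\cdot,y)$ is univalent, so Koebe's
theorem controls its distortion with absolute constants. The function
$\partial_{\bar x}\cX$ is bounded and has no zeros. By Harnack's inequality, its
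logarithm has $y$-derivative $O(\log(1/|\beta|))$. In the range considered,
$\Gamma_2$ varies by $O(|\beta|^{1/2})$. Solving $\Delta=0$ gives (1) and (3).

The critical value of $\Delta(\cdot,\bar x)$ has $\bar x$-derivative
$-\partial_{\bar x}\cX\asymp\beta$. Its variation in a direction $\dot\delta$ is the
value of $(\partial_y\Gamma_1+O(\ve_0))\dot\delta$ at the critical point.
Integration from $\delta$ to $\delta'$ gives (2).
\end{proof}

Call $V\subset\mathbb R$ \emph{ample at} $v$ if, for all $0<r\le1$, each of the
intervals $v\pm[r/C_1,r]$ contains a Cantor subset of $V$ with thickness at least
$1/C_1$ and diameter at least $r/C_1$. Recall that $\lambda<0$. By (H2), bounded
distortion and Lemma \ref{l:fold}(2), we can fix $C_1$ so that the following
holds.
\begin{enumerate}[(H3)]
\item Suppose that Lemma \ref{l:fold} applies to the leaf $y=0$. In any affine
coordinate $X=(x_1-x)/s$ with $0<|s|<\ve_0^2$, the tips of the leaves of norm less
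than $\ve_0|\beta|$ form a set which is ample at the tip of $y=0$.
\end{enumerate}

\section{Passage through a saddle-node}

Consider a family $F_t$ in one or two variables, not necessarily invertible. It
has a \emph{generic saddle-node} at $t^*$ if $F_{t^*}$ has a real fixed point with
multiplier $1$, the other multiplier (if any) has modulus less than one, and the
central component has non-zero coefficients of $t-t^*$ and of $x^2$.

The basin carries a Fatou coordinate $\Phi$, with $\Phi\circ F_{t^*}=\Phi+1$. The
outgoing separatrix has a parametrization $\Psi$, with
$\Psi(w+1)=F_{t^*}\Psi(w)$. The \emph{Lavaurs map} of phase $\varphi$ is
\[
\cL_\varphi=\Psi(\Phi+\varphi).
\]
Up to a translation of $\varphi$, it depends only on $F_{t^*}$. Convergence of
high iterates to $\cL_\varphi$ is due to Lavaurs \cite{La} in one variable and to
Bedford, Smillie and Ueda \cite{BSU} in two. We need the next term of the
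expansion, and uniformity in the family.

\begin{lemma}[Passage Lemma]\label{l:pass}
Let $\zeta_0$ be a real point of the basin and $\zeta_1$ a real point of the
separatrix. Normalize the phase so that $\cL_0(\zeta_0)=\zeta_1$. There are
$\vartheta\ne0$ and real univalent functions $t_n$ such that, on a polydisc
around $(\zeta_0,0)$,
\begin{align*}
t_n(\varphi)&=t^*+\vartheta n^{-2}+O(n^{-3}),\\
F^n_{t_n(\varphi)}(\zeta)&=\cL_\varphi(\zeta)+n^{-2}\mathcal M(\zeta,\varphi)+O(n^{-3}).
\end{align*}
The objects $t^*,\vartheta,\cL,\mathcal M$ depend holomorphically on the family,
and the estimates are uniform for nearby real families. All but $o(n)$ of the $n$
iterates lie in any given neighborhood of the fixed point.
\end{lemma}

\begin{proof}
We treat two variables; in one variable, omit $y$. Straighten the formal center
manifold to high order. On it, $(x,t)\mapsto(F_t(x),t)$ is unipotent, hence the
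time-one map of a formal vector field. Truncate this field, apply Weierstrass
preparation, and rescale. We obtain coordinates $(x,y)$, a parameter $u$, and a
vector field $V_u(x)\partial_x$ with
\[
\frac1{V_u(x)}=\frac{1+b(u)x}{x^2+u}+\text{holomorphic},
\]
such that the image $(x',y')$ of $(x,y)$ satisfies
\begin{equation}\label{nf}
x'=\exp(V_u)(x)+O(|y|+\varrho^{12}),\qquad |y'|\le\lambda_1|y|+O(\varrho^{12}).
\end{equation}
Here $\varrho=|x|+|u|^{1/2}$ and $\lambda_1<1$. All these operations are holomorphic
in the family.

Fix a small $\eta>0$. Let $x^\pm(w)$ be the solutions of $dx/dw=V_u(x)$ with
$x^\pm(0)=\pm\eta$. For $u>0$, the flow goes from $-\eta$ to $\eta$ in time
\[
\tau(u)=\pi/\sqrt u+\tau_0(u),
\]
where $\tau_0$ is holomorphic at $0$. Define $u=u_n(\varphi)$ by $\tau(u)=n-\varphi$.
Then $u_n=\pi^2n^{-2}+O(n^{-3})$, and $x^-(w)=x^+(w-n+\varphi)$. This defines $t_n$.
Composing with fixed iterates and translating $\varphi$, we may assume that
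$\zeta_0$ has $x=-\eta$ and $|y|<\eta^4$, and that $\zeta_1$ is near $x=\eta$.

We need two estimates on the flow, for $|\operatorname{Im}w|\le2$ and a small
constant $c_0$.
\begin{itemize}
\item If $|u|\le c_0m^{-2}$, $m\ge1/\eta$ and $-2\le\operatorname{Re}w\le2m$, then at
$x^-(w)$ and at $x^+(-w)$ we have $\varrho\asymp(1/\eta+|w|)^{-1}$ and
$V_u\asymp\varrho^2$. Indeed, $-1/x$ moves with speed close to $1$.
\item If $u=u_n(\varphi)$, the same holds at $x^-(w)$ throughout the passage, with
$\min(|w|,|n-w|)$ in place of $|w|$. The two ends are covered by the first
estimate. In the middle, rescaling by $\sqrt u$ gives a small perturbation of
$Z'=1+Z^2$ near a compact real segment, since $\arg u=O(1/n)$.
\end{itemize}
By \eqref{nf}, one iterate changes the time coordinate $w$ by $1+e$, where
$e=O((|y|+\varrho^{12})/\varrho^2)$. Along an orbit,
$y_j=O(\lambda_1^j|y_0|+\varrho_j^{12})$. The sum of the errors $e$ is thus
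$O(\eta^2)$, and by induction the orbit stays where the estimates hold. This also
proves the last assertion of the lemma.

For $|u|\le c_0m^{-2}$, let $w_m$ be the time coordinate of $F^m(\zeta)$, and put
\[
\Phi_m=w_m-m,\qquad \Psi_m(w)=F^m(x^+(w-m),0),\qquad
H_m=\Psi_m(\Phi_m+\varphi).
\]
Then $\Phi_{m+1}-\Phi_m=O(m^{-10})$. The map $(w,y)\mapsto F^m(x^+(w-m),y)$ is
holomorphic and bounded for $|y|\le m^{-4}$. Cauchy's estimate and \eqref{nf} give
$\Psi_{m+1}-\Psi_m=O(m^{-8})$. Hence $H_{m+1}-H_m=O(m^{-8})$ on a $u$-disc of radius
$\asymp m^{-2}$, and the $j$-th Taylor coefficient of this difference is
$O(m^{2j-8})$. Summing over $m$, we find $\cL_\varphi$ and $\mathcal M_1$, holomorphic
in the family, with
\[
H_m=\cL_\varphi+u\mathcal M_1+O(|u|^2+m^{-7})\qquad(|u|\le c_0m^{-2}/2).
\]
The limits of $\Phi_m$ and $\Psi_m$ at $u=0$ are $\Phi$ and $\Psi$.

Finally, take $u=u_n(\varphi)$ and let $m$ be a small fixed fraction of $n$. The
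middle $n-2m$ iterates contribute an error $O(n^{-9})$ to $w$, and end with
$y=O(n^{-12})$. So $F^n=H_m+O(n^{-8})$, which gives the expansion.
\end{proof}

\section{Towers of saddle-nodes}

This section is one-dimensional.

\subsection{Models}
Put $T(X)=X^2-2$. By \cite[\S6.2]{PT}, $T$ has dynamically defined Cantor sets in
$(-2,2)$ of arbitrarily large thickness, whose complements in $[-2,2]$ have
arbitrarily short components. Fix one, $K_*$. How thick it must be and how short
these components must be depends only on $C_1$; see the proof of Lemma
\ref{l:tower}.

A \emph{model} consists of the following data, depending on $|t|\le t_0$.
\begin{enumerate}[(M1)]
\item Maps $P_t$ on $|X|\le10$, sufficiently close to $T$ or to $T^2$. Let $p_t$ be
the fixed point near $2$, and $\Lambda>1$ its multiplier. The equation
$P_0^2(X)=p_0$ has two simple real solutions near $0$, separated by a critical
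point.
\end{enumerate}
Let $\xi$ be a linearizing coordinate on a neighborhood $|\xi|\le1$ of $p_t$ of
fixed size, positive to the left of $p_t$. There we write $\Lambda^k$ for $P^k$. An
\emph{excursion} is a word which sends a \emph{base point} in $0<\xi<1$ to $\xi=0$
with non-zero derivative. The two solutions in (M1) give excursions of both
orientations. Composing with $\Lambda^k$, we can make their base points
arbitrarily small.
\begin{enumerate}[(M1)]
\setcounter{enumi}{1}
\item A point $v(t)$ near $-2$ such that $P_t(v(t))-p_t$ has a simple zero at
$t=0$.
\item A sequence of maps which, for $|\kappa_N||\xi-c_N|^2\le r_0$, have the form
\[
G_N(\xi,t)=v_N+\kappa_N(\xi-c_N)^2\bigl(1+O(|\kappa_N|^{1/2}|\xi-c_N|)\bigr).
\]
Here $v_N,\kappa_N,c_N$ are functions of $t$, the sign of $\kappa_N$ is constant,
$|\kappa_N(t)|\asymp|\kappa_N(0)|\ge1$, and
\[
\kappa_N(v_N-v)\to0,\qquad c_N\to c_*.
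\]
The point $c_*>0$ lies to the left of the base points of two excursions of
opposite orientations.
\end{enumerate}

``Sufficiently close'' in (M1) means the following. First, $K_*$ has a
continuation $K$ of nearly the same thickness \cite[\S4.3]{PT}. Second:
\begin{equation}\label{descent}
\parbox{0.84\textwidth}{For $k\in K$ and small $r$, an iterate of $P$ has an inverse
branch from $|\xi|\le1$ into $D(k,r)$ whose derivative is $\asymp r$.}
\end{equation}
To see this, note that a suitable iterate expands part of $D(k,r)$ onto a disc of
fixed size centered on $K$. The preimages of $0$ under $T^2$ are dense in $[-2,2]$
and non-critical. So, if $P$ is close enough to $T$ or $T^2$, this disc contains a
non-critical preimage of a solution in (M1), taken from a finite list.

The \emph{quartic model} is
\[
P_t(X)=(X^2-2-\ve)^2+b_0+t,\qquad v(t)=b_0+t,
\]
with $\ve>0$ small and fixed, and $b_0\approx-2$ chosen so that $b_0=-p_0$. Then
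$p_0=2+2\ve/7+O(\ve^2)$ and $P_0(0)=2+26\ve/7+O(\ve^2)$, which gives (M1). The
derivative in (M2) is close to $-15+1/15$. For (M3) take a constant sequence: an
iterate of $P$ sending a small $c_*>0$ non-critically to the critical point
$\sqrt{2+\ve}$, followed by $P$.

\subsection{Gates}
A \emph{tangency} is a map $J(X,t)$ from a neighborhood of $v$ to the $\xi$-plane,
with $\partial_XJ\ne0$, such that $J(v,t)$ has a simple zero at $t=0$. By (M2),
$J_0=P$ is one.

\begin{lemma}\label{l:gate}
Let $J$ be a tangency. For large $l$, and then large $N$, the map
$R=\Lambda^l\circ J\circ G_N$ has a generic saddle-node at a parameter $t^*$, with
the following properties.
\begin{enumerate}[\rm(1)]
\item $J(v,t^*)=\Lambda^{-l}(c_*+o(1))$.
\item The point $\Lambda^lJ(v,t^*)$ lies in the basin, and its orbit is
non-critical.
\item The separatrix reaches, non-critically, all points of $(0,1)$ on one side of
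the saddle-node.
\item If $P$ and $G_N$ do not depend on $t$ and $J\circ G_N$ is concave, then
$W=J\circ G_N$ has a simple zero $w(t)$ near $c_*$, and $\log W'(w(t))$ has non-zero
derivative at $t^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $J\circ G_N=a_0(t)+\kappa(\xi-c_N)^2(1+\theta)$, where $\kappa\asymp\kappa_N$.
In the coordinate $Z=\Lambda^l\kappa(\xi-c_N)$, the map $R$ is
\[
Z\mapsto a+Z^2(1+\theta),\qquad a=\Lambda^l\kappa(\Lambda^la_0-c_N).
\]
On bounded sets, $\theta\to0$ as $l\to\infty$, uniformly in $N$. So there is a
generic saddle-node near $a=1/4$, $Z=1/2$. The point $\Lambda^lJ(v)$ has coordinate
$a+O(\Lambda^{2l}\kappa_N(v-v_N))$. This gives (1) and (2).

After decreasing $r_0$, we have $|\theta|<1/100$ and $R$ has only one critical
point. Real points beyond the saddle-node then increase in $Z$ until they leave
the domain of $R$. The image of that domain has $\xi$-radius $\asymp\Lambda^l$. This
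gives (3).

In (4) we have $a_0(t^*)>0$ and $\kappa<0$. Thus
$W'(w)=\pm2(|\kappa|a_0)^{1/2}(1+O(a_0^{1/2}))$ on a $t$-disc of radius
$\asymp a_0(t^*)$. Its logarithmic derivative is $(1+o(1))a_0'/2a_0\ne0$.
\end{proof}

We call $R$ a \emph{gate}. A \emph{system} is a finite list of maps depending on one
parameter, regarded as a point of a Banach space of bounded holomorphic maps.
The system of level $0$ consists of $P$ and the finitely many $G_N$ that will be
used.

Suppose that we have a system of level $i$, with parameter $t_i$, and a word $J_i$
which is a tangency. Form the gate $R_i$. Choose an excursion $E_i$ whose base
point is reached by the separatrix, and the Lavaurs map which sends
$\Lambda^lJ_i(v)$ to that point at phase $0$. Choose a large \emph{passage time}
$n\le\infty$. The system of level $i+1$ has the phase as its parameter $t_{i+1}$. It
is obtained by substituting $t_i=t_n(t_{i+1})$ in all maps and adding
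\[
Y_{i+1}=R_i^n\circ\Lambda^l\circ J_i .
\]
For $n=\infty$ we substitute $t_i=t_i^*$, and replace $R_i^n$ by $\cL_{t_{i+1}}$. The
word $J_{i+1}=E_i\circ Y_{i+1}$ is then a tangency.

The choices of $l$, $N$ and $E_i$ are made once, for the model with all passage
times infinite. They define operations $\cG_n$ on nearby systems. By Lemma
\ref{l:pass},
\begin{equation}\label{G}
\cG_n=\cG_\infty+n^{-2}\mathcal D+O(n^{-3}),
\end{equation}
where $\cG_\infty$ and $\mathcal D$ are holomorphic. Passage times not yet chosen are
always understood to be infinite.

\subsection{Steering}
Fix integers $m,q\ge1$. A \emph{tower} consists of the gate $0$, followed by
\emph{blocks} numbered $0,\dots,m$. Each block consists of $2q$ \emph{active} gates
and one closing gate. The gate $0$ and the closing gates keep $n=\infty$ for now.
From level $1$ on, $P$, $K$ and $v$ are therefore frozen at $t=t_0^*$.

If $e$ is the closing gate of block $j$, the \emph{channel} $h_j$ is a map
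$P^k\circ J_e(\cdot,t_e^*)$, with values in the $X$-plane. It does not depend on
later passage times. We write $J_\tp$ for the tangency after the last gate, and
$t_\tp$ for its parameter.

\begin{lemma}[Tower Lemma]\label{l:tower}
Every model has a tower, with intervals $I_0,\dots,I_m$ near $v$, a number
$\ve_1>0$, and a neighborhood $\cU$ of its level $0$ system, such that the following
hold for real systems in $\cU$ and all sufficiently large passage times.
\begin{enumerate}[\rm(1)]
\item $h_j$ is univalent on a fixed complex neighborhood of $I_j$. If $V$ is ample
at a point within $\ve_1$ of $v$, and $|r|\le\ve_1$, then $h_j(X)+r\in K$ for some
$X\in V\cap\operatorname{Int}I_j$.
\item Let $i$ be an active gate of block $j$, the earlier passage times being
chosen. Giving it the time $n$ instead of $\infty$ changes $h_j(X)$, for $X\in I_j$,
by $\alpha_in^{-2}+O(n^{-3})$. Here $\alpha_i\asymp1$ has a fixed sign.
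\end{enumerate}
All constants are uniform.
\end{lemma}

\begin{proof}
With infinite times at the later gates, $h_j$ is a holomorphic function of the
system of level $i+1$. By \eqref{G}, the expansion in (2) holds, and $\alpha_i$ is
the derivative of this function in the direction $\mathcal D$. We call such a
derivative the \emph{$i$-rate}. By continuity, it suffices to arrange (1) and
$\alpha_i\ne0$ for the model with all times infinite.

Before each active gate $i$, choose the orientation of $E_{i-1}$ so that
$J_i\circ G_N$ is concave. Lemma \ref{l:gate}(4) gives an excursion $W_i$ with base
point $w_i$. On the maps of level at most $i$, the direction $\mathcal D$ acts as
$\vartheta\,\partial_{t_i}$. So $\log W_i'(w_i)$ has non-zero $i$-rate. Its $i'$-rate is
zero for $i'>i$, since it is frozen by then.

Let $e$ close block $j$. We take $E_{e-1}$ of the form
\[
W_{i_r}\circ\Lambda^k\circ\dots\circ W_{i_1}\circ\Lambda^k\circ E .
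\]
Here $E$ is an excursion of level $0$ reached by the separatrix, and
$\{i_1,\dots,i_r\}$ is a set of active gates of the block. Let $\chi$ be the value of
$\partial_XJ_e(v,t)$ at the parameter where $J_e(v,t)=0$. As $k\to\infty$,
\[
\log\chi-rk\log\Lambda\ \longrightarrow\ \chi_0+\sum_{a=1}^r\log W_{i_a}'(w_{i_a}),
\]
where $\chi_0$ does not depend on the chosen set. The convergence is uniform under
complex variations which keep the frozen maps of level $0$ fixed, so the rates
converge too. Go through the active gates from the last to the first, including
or omitting $W_i$ so that the limiting $i$-rate is non-zero. This does not affect
the rates already treated. Fix a large $k$.

Let $l$ be the integer of the closing gate. Under the same variations,
\[
J_e(X,t_e^*)=\chi\cdot(X-v)+O(|X-v|^2)+O(\Lambda^{-l}).
\]
Put $I_j=v\pm[r_j/2C_1,2r_j]$, with the sign for which $\chi\cdot(X-v)>0$. Take $r_j$
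small and then $l$ large. By Cauchy's estimate, $J_e(\cdot,t_e^*)$ is nearly affine
near $I_j$, and its $i$-rates are close in ratio to those of $\chi\cdot(X-v)$. This
gives (2).

Choose the power of $P$ in $h_j$ so that $h_j(I_j)$ lies in $0<\xi<1$ and has
$\xi$-length at least $1/100$. The distortion of $h_j$ on $I_j$ is bounded by an
absolute constant. So $h_j(V\cap\operatorname{Int}I_j)+r$ contains a Cantor set near
$[-2,2]$ whose thickness and diameter are bounded below in terms of $C_1$ alone.
For a suitable $K_*$, the Gap Lemma gives (1).
\end{proof}

Put $Q=(4/3)^q$. A \emph{half-block} consists of the first or the last $q$ active
gates of a block. Let $\varsigma_j$ and $\varsigma_j'$ be the signs of $\alpha_i$ at the
first gates of the two halves of block $j$.

\begin{lemma}[Steering Lemma]\label{l:steer}
Let $X\in I_j$, and suppose that the next gates to be chosen form a half of block
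$j$, with sign $\varsigma$. If $0<\varsigma(w-h_j(X))\le r$ and $r$ is small, their passage
times can be chosen so that $|w-h_j(X)|\le r^Q$. This changes all later systems by
$O(r)$.
\end{lemma}

\begin{proof}
Suppose that the error $e=w-h_j(X)$ has the sign of $\alpha_i$. Choose $n$ with
$\alpha_in^{-2}=e+O(|e|^{3/2})$. Consecutive values of $n^{-2}$ differ by $\asymp n^{-3}$.
After changing $n$ by a bounded amount, the new error is therefore non-zero, has
any prescribed sign, and has modulus $O(|e|^{3/2})\le|e|^{4/3}$. Repeat this $q$
times. The last assertion follows from \eqref{G}.
\end{proof}

\section{Units and tuned boxes}

We now describe how a model sits inside the surface dynamics. Fix a model with a
tower. Let $O$ be a saddle-node of a word in $F_0,F_1,\Gamma$, with Lavaurs map $\cL$.
A \emph{unit of size} $S$ for $O$ is a family of crossed maps
\[
\Theta_t=B'\circ\cL_{\varphi(t)}\circ B,\qquad |t|\le t_0,
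\]
together with the data below. Here $B,B'$ are words in $F_0,F_1$ and the maps
$\Gamma$, and $\varphi$ is real and univalent. The values of $\Theta_t$ lie in one
horizontal curve $\gamma$, a piece of the separatrix.
\begin{enumerate}[(U1)]
\item There is a coordinate $X=(x_1-x)/s$ on $\gamma$, with $|x_1-c|<|c|/4$ and
$e^{-S}<|s|<\ve_0^2$. Certain words in $F_0,F_1,\Gamma,\Theta_t$, each ending with
$\Theta_t$, induce on $\gamma$ a level $0$ system which belongs to $\cU$.
\item For $t=t_0^*$ we have $|\cX|<\ve_0$. The leaf $y=0$ has a tip whose
$X$-coordinate is within $\ve_1$ of $v$, and $|\beta|>e^{-S}$.
\item For $t=t_0^*$, an \emph{exit word} maps part of $\{|\xi|<1\}\subset\gamma$ onto a
horizontal curve $\gamma^\out$. Its inverse branch has derivative of modulus greater
than $e^{-S}$.
\end{enumerate}
All inequalities are strict. A unit of size $S$ also has every larger size. By
Lemma \ref{l:pass}, a unit persists under small changes of parameter which
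preserve the saddle-node.

We always take $S$ larger than a constant $S_0$ depending on the models and towers
in use. Multiplicative constants coming from them are then absorbed in $e^S$, so
the constants $C$ in exponents do not depend on them.

Write $\Theta=\Theta_{t_0^*}$, and let $X_\delta$ be the $X$-coordinate of the tip of
$\delta$. A \emph{box of size} $S$ is a set
\[
U=\{|x-x_\delta|\le\rho,\ |y-\delta(x)|\le\rho^2\},\qquad\rho=e^{-C_2S},
\]
where $C_2$ is fixed in the next section. We write $\frac12U$ for the set with both
bounds halved. The box is \emph{tuned} to the unit if $\|\delta\|<\ve_0|\beta|$,
$X_\delta\in\operatorname{Int}I_1$, and
\[
\dist\bigl(h_1(X_\delta)+\varsigma_1e^{-S},\,K\bigr)<e^{-S}/10 .
\]

\begin{lemma}[Tuning Lemma]\label{l:tune}
Consider a unit of size $S$, a block $j$, and $e^{-2S}\le r\le e^{-S}$. There is a
word $\omega$, of length between $S$ and $CS$, such that every real horizontal curve
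$\delta$ in the image of $F_\omega$ satisfies $\|\delta\|<\ve_0|\beta|$,
$X_\delta\in\operatorname{Int}I_j$ and
\[
\dist\bigl(h_j(X_\delta)+\varsigma_jr,\,K\bigr)<r/100 .
\]
\end{lemma}

\begin{proof}
By (H3), (U2) and Lemma \ref{l:tower}(1), some leaf $\delta$ satisfies
$h_j(X_\delta)+\varsigma_jr\in K$. By Lemma \ref{l:fold}(2), $X_\delta$ is Lipschitz in
$\delta$ with constant $Ce^{2S}$. Truncate the past itinerary of the leaf and apply
(H1).
\end{proof}

The shift $\varsigma_jr$ provides the sign needed for steering. Suppose that
$h_j(X)+\varsigma_jr$ is within $r/2$ of $k\in K$. By \eqref{descent} and (U3), there is
a word $Z_j$ from $\gamma$ onto $\gamma^\out$ whose inverse branch $\iota_j$ satisfies
\begin{equation}\label{iota}
\iota_j(\{|x|\le1\})\subset D(k,r/10),\qquad|\iota_j'|\ge e^{-4S}.
\end{equation}
Every real $w\in D(k,r/5)$ satisfies $0<\varsigma_j(w-h_j(X))\le2r$. So it can be used
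as a target in Lemma \ref{l:steer}.

\section{Renewal of units and critical chains}

\begin{proposition}\label{p:renew}
There are $L,C_2,m,q$, depending only on $F_0$, $F_1$ and the maps $\Gamma$, with the
following property. Let a saddle-node $O$ of $f_z$ unfold generically along an
analytic curve of parameters. Suppose that it has a unit of size $S\ge S_0$ and a
tuned box $U$ of size $S$. Let $\omega_*\in\{0,1\}^k$ with $k\le S$. Then there are
parameters $z'\to z$ on the curve, and integers $N\to\infty$, such that:
\begin{enumerate}[\rm(1)]
\item $f_{z'}$ has a saddle-node $O'$ which unfolds generically along the curve and
has a unit of size $LS$ on the quartic model.
\item There is a box $U'$ of size $LS$, tuned to this unit, with
$f_{z'}^N(U)\subset\operatorname{Int}\frac12U'$. Here $f_{z'}^N$ is a word in $F_0,F_1$
and the maps $\Gamma$ which contains $F_{\omega_*}$.
\item The invariant probability measure on the orbit of $O'$, and the empirical
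measures of length $N$ of the real points of $U$, converge uniformly to the
invariant probability measure on the orbit of $O$.
\end{enumerate}
If $f_z$ has a second saddle-node which persists along the curve and has a unit of
size $LS$, then $U'$ can be tuned to that unit instead.
\end{proposition}

\begin{proof}
In Steps 1--3 we work at the parameter $z$ and allow Lavaurs maps as letters. They
are removed in Step 4. The constants are chosen in the order
$L,C_3,C_4,C_2,m,q$. Terms $o(1)$ tend to zero as $S\to\infty$.

We use one observation repeatedly. Suppose that a word $Z$ maps part of $\gamma$
onto a horizontal curve, with inverse branch $\iota$. Then $Z\Theta$ is crossed, with
function $\cX(\iota(\bar x),y)$. Each curve has the same critical point for $Z\Theta$
as for $\Theta$.

\smallskip\noindent\emph{Step 1: two new folds.}
Apply Lemma \ref{l:tune} to block $0$ with $r=e^{-2S}$, and call the resulting word
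$\omega_1$. Let $\omega_2=0^{N_1}$, with $N_1$ chosen below. Put
$\gamma_i=F_{\omega_i}(\gamma^\out)$, and let $x_i$ be the critical point of $\gamma_i$.

Let $Z_0$ be the word in \eqref{iota} for the tip of $\gamma_1$. Let $Z$ be a fixed
power of $P$ followed by the exit word. We take the power so large that the
inverse branch of $Z$ has its values in the range of $J_\tp(\cdot,t_\tp)$ for all
small $t_\tp$. Define crossed maps
\[
\Theta_1=F_{\omega_2}\circ Z_0\circ h_0\circ\Theta,\qquad
\Theta_2=F_{\omega_1}\circ Z\circ J_\tp\circ\Theta .
\]
The map $\Theta_i$ takes its values in $\gamma_{3-i}$.

We shall place the tip of $\gamma_i$ under $\Theta_i$ within $o(1)$ of $x_{3-i}$. The
coefficient $A_i$ of Lemma \ref{l:fold}(1) at such a tip can already be computed up
to a factor $1+o(1)$. Indeed, it is a product of derivatives of the displayed
maps, and the choices still to be made change $h_0$ and $J_\tp$ only by
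$O(e^{-S})$. Fix these approximate values of $A_i$. Since $\sigma<0$, we can arrange
$cA_i>0$ by adding a $0$ at the beginning of $\omega_i$ if necessary. By (H1),
(U1)--(U3) and \eqref{iota},
\[
|A_i|\to\infty,\qquad|A_2|\le e^{CS},\qquad|A_1|\le|\sigma|^{N_1}e^{CS}.
\]
Put
\[
s_1=(A_1^2A_2)^{-1/3},\qquad s_2=(A_1A_2^2)^{-1/3},\qquad X_i=(x_i-x)/s_i .
\]
Then $s_2=A_1s_1^2$ and $s_1=A_2s_2^2$. Since $|\lambda||\sigma|^{2/3}<1$, we can choose
$N_1\le CS$ so that
\begin{equation}\label{past}
|\lambda|^{N_1}|A_2/s_1|\le e^{-S}.
\end{equation}
All of $|A_i|$ and $1/|s_i|$ are now at most $e^{CS}$.

Use the first half of block $0$ to steer the tip of $\gamma_1$ to the point
$X_2=-2-\ve$ of $\gamma_2$. This is possible by \eqref{iota} and Lemma \ref{l:steer}.
The error in $X_2$ is at most $e^{CS}(2e^{-2S})^Q$, which is $o(1)$ for large $q$. The
later systems change by $O(e^{-2S})$. Leave the other times of block $0$ infinite.
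From now on $\Theta_1$ is fixed.

\smallskip\noindent\emph{Step 2: the new unit.}
What follows remains valid if $J_\tp$ is changed by $O(e^{-S})$. Since $J_\tp$ is a
tangency, there is a real univalent function $t\mapsto t_\tp$ for which the tip of
$\gamma_2$ under $\Theta_2$ is $X_1=b_0+t$. By Lemma \ref{l:fold}(1), the maps induced
by $\Theta_1\Gamma$ and $\Theta_2\Gamma$ are, on bounded sets,
\[
g_1(X_1)=X_1^2-2-\ve+o(1),\qquad g_2(X_2)=X_2^2+b_0+t+o(1).
\]
Hence $P_t'=g_2\circ g_1$ tends to the quartic model. We claim that $\Theta_2$, with
the curve $\gamma_1$ and the coordinate $X_1$, is a unit of size $LS$, apart from
the Lavaurs maps still to be removed.

We have just checked (U1). The bound on $\cX$ in (U2) is inherited from $\Theta$. By
\eqref{past} and Lemma \ref{l:fold}(2), the tips of $\gamma_2$ and of $y=0$ differ by
$o(1)$ in $X_1$. This gives (U2).

For (U3), note that $x=0$ corresponds to $X^*=x_1/s_1>0$. A fixed power of $F_0$ maps
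part of the disc $|x|<|c|/4$ on $\gamma_1$ onto a horizontal curve. In the coordinate
$X_1$, this disc lies in $D(X^*,X^*/2)$. Pull it back alternately by $g_2$ and $g_1$,
using the branches in the sector $\{|\arg X|\le\pi/4,\ |X|\ge1\}$. By Lemma
\ref{l:fold}(1), these branches have the form
\[
Y\mapsto\bigl((Y-a_i)/(1+\theta)\bigr)^{1/2},\qquad a_i\approx-2,\quad|\theta|<1/100 .
\]
They preserve the sector, and their derivatives are $\asymp Y^{-1/2}$. The range
condition of that lemma holds at each step because the $|A_i|$ are large. After
$O(\log S)$ steps we reach $|Y|\le10$. There $\theta=o(1)$, and a bounded number of
further steps brings us into $|\xi|<1$. The product of the derivatives is at least
$S^{-C}/X^*\ge e^{-CS}$.

This proves the claim, with $L$ independent of $m$ and $q$. We also record a
Lipschitz estimate. If $J_\tp$ is changed by $O(\mu)$ and the function
$t\mapsto t_\tp$ is kept, then $P_t'$ and the $X_1$-coordinates of all tips change by
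at most $e^{CS}\mu$.

\smallskip\noindent\emph{Step 3: the critical chain.}
Put $\mu=e^{-C_3S}$, where $C_3$ is so large that
$e^{CS}\mu\le e^{-(L+1)S}$ in the last estimate. Let $\delta_1$ be the curve of $U$. We
treat the blocks $j=1,\dots,m$ in turn. At the start of block $j$ we have a curve
$\delta_j$ with
\begin{equation}\label{inv}
\dist\bigl(h_j(X_{\delta_j})+\varsigma_je^{-S},\,K\bigr)<e^{-S}/2 .
\end{equation}
For $j=1$ this holds because $U$ is tuned and Step 1 changed $h_1$ by $O(e^{-2S})$.
Let $Z_j,\iota_j$ be as in \eqref{iota}. We proceed in three stages.

(a) Use the first half of the block to steer $h_j(X_{\delta_j})$ to
$\iota_j(0)-\varsigma_j'\mu$. For large $q$ the error is less than $\mu/10$.

(b) Choose a word $\omega$ by Lemma \ref{l:tune}, using the current systems. If $j<m$,
apply it to block $j+1$ with $r=e^{-S}$. If $j=m$, carry out Step 2 now, and apply it
to block $1$ of the new unit with $r=e^{-LS}$. In the variant with a second
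saddle-node, use its unit here instead. Put
\[
\widehat\omega=0^{N_2}\,\omega_*\,\omega,\qquad
\delta_{j+1}=F_{\widehat\omega}(\gamma^\out).
\]
We choose $N_2\le CC_3S$ so that $\iota_j\circ\iota_{\widehat\omega}$ has its values in
$D(\iota_j(0),\mu/10)$.

(c) Use the second half of the block to steer $h_j(X_{\delta_j})$ to
$\iota_j\circ\iota_{\widehat\omega}(x_{\delta_{j+1}})$. The initial error has the sign
$\varsigma_j'$ and modulus at most $2\mu$. The final error is at most $(2\mu)^Q$.

Stage (c) changes the later systems by $O(\mu)$. So \eqref{inv} holds for $j+1$ when
$j<m$. When $j=m$, the Lipschitz estimate of Step 2 shows that $\delta_{m+1}$ still
satisfies the tuning condition for the new unit. Indeed, the frozen parameter, the
channel and the Cantor set of that unit are Lipschitz functions of its system. The
target point $x_{\delta_{j+1}}$ is not moved by stage (c), by the observation at the
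start of the proof. Later blocks do not change $h_j$.

Let $U_j$ be the box of width $\rho_j$ around the critical point of $\delta_j$. By Lemma
\ref{l:fold}(3), the word
$F_{\widehat\omega}\circ Z_j\circ h_j\circ\Theta\circ\Gamma$ maps $U_j$ into $\delta_{j+1}$,
within
\[
e^{C_4S}\bigl(\rho_j^2+(2\mu)^Q\bigr)
\]
of $x_{\delta_{j+1}}$, provided that this number is small. The constant $C_4$ depends on
$L$ and $C_3$, but not on $m$ or $q$. Put
\[
C_2=3C_4,\qquad\rho_1=e^{-C_2S},\qquad\rho_{j+1}=\rho_j^{3/2}.
\]
Choose $m$ with $(3/2)^m\ge L$. Then choose $q$ so that $(2\mu)^Q\le\rho_m^2$ and the
earlier requirements on $q$ hold. Each $U_j$ is mapped into the interior of
$\frac12U_{j+1}$, and $\rho_{m+1}\le e^{-C_2LS}$. So $U$ is mapped into the interior of
$\frac12U'$, where $U'$ is the box of size $LS$ on $\delta_{m+1}$.

\smallskip\noindent\emph{Step 4: removal of the Lavaurs maps.}
We keep the Lavaurs map of the last gate. It occurs once in $\Theta_2$, and does not
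occur in $\Theta_1$ or in the chain. The other gates with infinite passage time are
treated one by one, from the deepest to the gate $0$. For each, replace its Lavaurs
map by $R_i^n$, and $t_i^*$ by $t_n(t_{i+1})$, with $n$ large. At each such step, all
the maps concerned are fixed finite words in the maps being replaced. By Lemma
\ref{l:pass} they change arbitrarily little, and so do the last saddle-node and its
Lavaurs map.

Finally, replace the Lavaurs map of $O$ by an $n$-th iterate, at the corresponding
parameter of the curve. The last gate becomes a family of iterates of $f_{z'}$. As
$n\to\infty$, it converges on a two-dimensional neighborhood to a family with values in
$\gamma$, which induces the one-dimensional gate there. The limit has a generic
saddle-node with second multiplier $0$. Hence the iterates have a generic
saddle-node $O'$, and their Lavaurs maps converge by Lemma \ref{l:pass}. All changes
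of parameter were real and univalent, so $O'$ unfolds generically along the curve.
Also $z'\to z$.

The conditions on crossed maps, units, tuning and the image of $U$ are strict
conditions on compact sets. They therefore hold for large $n$. A second unit, if
present, persists because $z'\to z$. This proves (1) and (2).

The word defining $O'$ and the word applied to $U$ both contain the long passage
near $O$. The number of their other letters does not depend on $n$. The last
assertion of Lemma \ref{l:pass} gives (3).
\end{proof}

\section{Detection of wandering domains}

\subsection{The first unit}

\begin{lemma}\label{l:first}
Suppose that the tangency of $\Gamma$ unfolds generically at $z$ along an analytic
curve. Arbitrarily close to $z$ on this curve there is a parameter with a generic
saddle-node which has a unit, of some size and on some model.
\end{lemma}

\begin{proof}
Take $k$ large, with the parity for which the fold $F_0^k\Gamma$ opens towards $x=0$.
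Its values satisfy $y=O(|\lambda|^k)=o(\sigma^{-2k})$. Rescale $x$ by a factor
$\asymp\sigma^{-k}$, and $y$ by $\lambda_2^k$ with $|\lambda|<\lambda_2<\sigma^{-2}$. After
rescaling the parameter too, Lemma \ref{l:fold} shows that the map converges to
$(X,Y)\mapsto(X^2+a,0)$. So it has a generic saddle-node $O$ near $a=1/4$. The tip of
$y=0$ lies in the basin, near $X=1/4$, where the level sets of $\Phi$ are nearly
vertical.

By Lemma \ref{l:fold}(1), $X$ increases under iteration along the separatrix until
the latter crosses $x=0$. By analyticity this crossing has finite order. The stable
manifold of the saddle contains arcs which accumulate on $x=0$, with slopes bounded
by a constant times their distance from it. The separatrix crosses one of them
transversally. By the inclination lemma, a word $B'$ maps a piece of the separatrix
onto a horizontal curve $\gamma$.

We let $B'$ end with $F_{0^i10^j}$, where $j$ is large. Then
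$\Theta_\varphi=B'\circ\cL_\varphi\circ F_0^k$ is crossed, with $|\cX|<\ve_0$, and the tip of
$y=0$ moves with non-zero speed in $\varphi$. Since $\|\gamma\|=O(|\lambda|^j)$, the map
induced by $\Theta_\varphi\Gamma$ on $\gamma$ rescales to $P_a(X)=X^2+a+o(1)$ as $j\to\infty$.
The tip $v(a)$ of $y=0$ differs from the critical value of $P_a$ by $o(1)$.

The parity of $j$ determines on which side of $y=0$ the curve $\gamma$ lies. Choose it
so that $v(a)$ is larger than the critical value, using Lemma \ref{l:fold}(2). Choose
the parity of $i$ so that the fold opens towards $x=0$. There is $a_0$ near $-2$ with
$P_{a_0}(v(a_0))=p_{a_0}$. Put $t=a-a_0$. The derivative in (M2) is close to $-8/3$. The
critical value lies to the left of $v$, which gives (M1). The pull-back argument of
Step 2 above, with one quadratic map, gives an exit word valid for small $t$.

To define $G_N$, apply in turn a power of $P$, an excursion, another power of $P$, the
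exit word, $F_0^N$, and $\Theta_t\Gamma$. The curve $F_0^N(\gamma^\out)$ is
$O(|\lambda|^N)$-close to $y=0$, and its coordinate $x$ depends on $\xi$ with bounded
distortion and derivative $\asymp\sigma^N$. Hence
\[
\kappa_N\asymp\sigma^{2N},\qquad v_N-v=O(|\lambda|^N).
\]
The first three letters make $c_*$ positive and as small as we wish. Since
$|\lambda|\sigma^2<1$, (M3) holds. We have thus found a model. With a tower on this model,
(U1)--(U3) hold for all large $S$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thmB}]
Lemmas \ref{l:start} and \ref{l:first} give a unit. Take $S$ large, and choose a tuned
box $U_0$ of size $S$ by Lemma \ref{l:tune}. Apply Proposition \ref{p:renew} repeatedly,
with sizes $L^kS$. Let $\omega_*$ run through all finite words, slowly enough for the
length condition.

Each inclusion obtained is an open condition on the parameter, and each change of
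parameter is as small as we wish. So the parameters can be made to converge to some
$z$ for which
\[
f_z^{N_k}(U_k)\subset\tfrac12U_{k+1}\qquad(k\ge0).
\]
Put $f=f_z$, and let $D$ be the set of real points of $\operatorname{Int}U_0$.

Each $U_k$ is biholomorphic to a bidisc, and the inclusion of $\frac12U_k$ in $U_k$
contracts the Kobayashi metric by a factor $1/2$. So the Kobayashi diameter in $U_k$
of the image of $U_0$ tends to zero. After each further letter, the image of $U_k$ lies
in $\mathbb B$, and each letter is a bounded number of iterates. By the Schwarz lemma,
$\operatorname{diam}f^n(D)\to0$.

The orbit of every $x\in D$ follows all finite itineraries of the horseshoe. Hence its
$\omega$-limit set contains the horseshoe. If two images of $D$ met, there would be
$n>0$ and $x\in D$ with $f^n(x)\in D$. Then $\dist(f^k(x),f^{k+n}(x))\to0$, so $f^n$ would
fix every point of the horseshoe. This is impossible, so $D$ is wandering.
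\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Lemma \ref{l:start} gives two tangencies with transverse tangency curves. Apply Lemma
\ref{l:first} to the first tangency, along the curve of the second. We get a
saddle-node $O_1$ with a unit. It persists on a curve $\Sigma_1$, along which the second
tangency unfolds generically. Apply Lemma \ref{l:first} along $\Sigma_1$. We get a
saddle-node $O_2$ with a unit, at a parameter so close that the first unit survives.

The curve $\Sigma_2$ of $O_2$ is transverse to $\Sigma_1$. In particular the two orbits
are distinct. Choose disjoint open neighborhoods $\mathcal V_1,\mathcal V_2$ of their
invariant measures, with disjoint closures. Take $S$ large enough for both units, and a
box $U_0$ tuned to the first.

Apply Proposition \ref{p:renew} to $O_1$ along $\Sigma_2$, and tune the next box to the
unit of $O_2$. The new saddle-node unfolds generically along $\Sigma_2$, so the two
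saddle-node curves are again transverse. Exchange the roles of the two saddle-nodes,
and continue alternately. As in the previous proof, the limit parameter has a
contracting wandering domain $D$ satisfying (1).

By Proposition \ref{p:renew}(3), we can keep the measures of the two saddle-nodes in
$\mathcal V_1$ and $\mathcal V_2$. We can also make each $N_k$ arbitrarily large compared
with the earlier ones. Then, for every $x\in D$, the empirical measure of length
$N_0+\dots+N_k$ lies in $\mathcal V_1$ for even $k$ and in $\mathcal V_2$ for odd $k$. These
are again open conditions on the parameter, so they can be preserved in the limit. This
proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Kiriki, Li and Soma \cite{KLS} proved that for every small $b\ne0$ there is an interval
$\mathcal J_b$ with the following property. For a dense set of $a\in\mathcal J_b$, a saddle
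fixed point of $f_{a,b}$ has a quadratic homoclinic tangency which unfolds generically in
$a$. The tangency curve is then a graph over $b$, and the Jacobian is $|b|$. Theorems
\ref{thmB} and \ref{thmA} give (i) and (ii).

The complex box $U_0$ has a bounded forward orbit, so its interior lies in a Fatou
component $\Omega$ of bounded orbits. Every limit of the iterates on $\Omega$ is constant on
$U_0$, hence on $\Omega$. If $\Omega$ had period $n$, we would again have
$\dist(f^k(x),f^{k+n}(x))\to0$ for $x\in D$, which was excluded above. As $f$ is invertible,
$\Omega$ is wandering.
\end{proof}

\end{document}
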